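\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\l{\lambda}\def\o{\omega}\def\eps{\varepsilon}
\def\bP{{\mathbf P}}\def\bE{{\mathbf E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Einstein relation for reversible diffusions in random environment: optimal rate and range of validity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the effective velocity $\ell(\l)$ of a reversible diffusion in a uniformly elliptic random environment under a constant force of strength $\l$. For environments with a finite range of dependence we expand $\ell(\l)$ to second order. It follows that the error in the Einstein relation is $O(\l)$ in every dimension, and that this rate is optimal. We also prove that the relation persists under a logarithmic mixing condition, and that it is false for general ergodic environments in every dimension $d\ge2$.
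\end{abstract}

\section{Introduction}

A particle that diffuses reversibly in a stationary random medium spreads, on large scales, like a Brownian motion with some covariance $\Sigma$. If a force $\l e_1$ is applied, it should acquire a velocity $\ell(\l)$. The Einstein relation is the statement that $\ell(\l)/\l\to\Sigma e_1$ as $\l\to0$. This paper answers two questions about it: how fast the convergence is, and whether ergodicity of the medium is enough.

Lebowitz and Rost \cite{LR} proved a weak form of the relation, in which time is kept of order $\l^{-2}$. It holds in any ergodic reversible medium. The true velocity is harder to reach, because time goes to infinity first. Komorowski and Olla \cite{KO} treated two-valued conductances in dimension $d\geq3$. Gantert, Mathieu and Piatnitski \cite{GMP} then proved the relation for uniformly elliptic diffusions with a finite range of dependence, by adapting the regeneration times of Shen \cite{Shen} to the scale $\l^{-2}$. The derivative of the steady state at $\l=0$ was identified with the corrector in \cite{MP} and, for random conductances, in \cite{GGN}. For one-dimensional walks explicit formulas are available, and ergodicity suffices \cite{LD,FS}. Higher order corrections in a periodic potential are computed in \cite{LPK}.

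The first rate in dimension $d\ge2$ is recent. For Lipschitz coefficients with a finite range of dependence, Bou-Rabee and Xu \cite{BX} bounded $|\ell(\l)/\l-\Sigma e_1|$ by $\l^{\beta}$ for some $\beta<1/4$. They conjectured that the sharp rate is $\l$ for $d\ge3$ and $\l\sqrt{\log(1/\l)}$ for $d=2$.

We prove that the sharp rate is $\l$ in all dimensions, for coefficients that need only be measurable. Thus the conjectured bounds hold, and the logarithm in dimension two is not needed. In fact we identify the term of order $\l^2$ in $\ell(\l)$. We then replace the finite range of dependence by a mixing rate $(\log r)^{-\gamma}$ with $\gamma>4d+1$. A hypothesis of this kind cannot be avoided: the relation can fail when the mixing rate is $1/\log r$.

The proof of the expansion compares two estimates of the mean displacement at times of order $\l^{-2}\log(1/\l)$. Up to such times the density of the environment seen from the particle is bounded by a power of $1/\l$. This crude bound lets us discard rare environments, and an energy inequality then compares the density with its first order approximation; see Sections \ref{sec:env} and \ref{sec:apriori}. Here we rely on the corrector bounds of Armstrong, Kuusi and Mourrat \cite{AKM} (see also \cite{GO}). On the other hand, at such times the regeneration structure of \cite{GMP} already determines $\ell(\l)$ up to any prescribed power of $\l$; see Section \ref{sec:renewal}. The two estimates are combined in Section \ref{sec:proof}.

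Mixing environments are treated in Section \ref{sec:mixing}, without regeneration times, by a multiscale scheme of the type used in \cite{BDR,BHT}. The counterexamples are in Section \ref{sec:counter}. They use the trapping mechanism behind the zero-speed walks of Solomon \cite{Sol}, in a direction transverse to the force.

\section{Model and statement of the theorems}

\subsection{Diffusions in a random environment}

Let $\R^d$ act measurably on a probability space $(\Omega,\mathcal A,\Q)$ by $(x,\o)\mapsto x.\o$. We identify a random variable $g$ with the stationary field $x\mapsto g(x.\o)$. We write $\av g$ for its mean and $\|g\|$ for its norm in $L^2(\Q)$, and we let $H^1$ be the space of $g\in L^2(\Q)$ with $\nabla g\in L^2(\Q)$. The environment consists of a real random variable $V$ and a random symmetric matrix $a$. The first two assumptions are in force throughout.

\medskip\noindent
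{\bf Assumption 1:} $\Q$ is invariant and ergodic under the action.

\medskip\noindent
{\bf Assumption 2:} $V$ is bounded, and $\kappa I\le a\le\kappa^{-1}I$ for some $\kappa>0$.

\medskip
Let $\mathcal H_U$ be the $\sigma$-field generated by the fields $V$ and $a$ on $U\subset\R^d$. Let $\alpha(r)$ be the supremum of $|\Q(\mathcal B\cap\mathcal B')-\Q(\mathcal B)\Q(\mathcal B')|$ over $\mathcal B\in\mathcal H_U$ and $\mathcal B'\in\mathcal H_{U'}$, where $U,U'$ are balls of radius $r$ at distance at least $r$. We shall use one of the following two conditions.

\medskip\noindent
{\bf Assumption 3:} there is $R_0$ such that $\mathcal H_U$ and $\mathcal H_{U'}$ are independent for all Borel sets $U,U'$ at distance greater than $R_0$.

\medskip\noindent
{\bf Assumption 3':} $\alpha(r)\le C(\log r)^{-\gamma}$ for all $r\ge2$, for some $C$ and some $\gamma>4d+1$.

\medskip
The unperturbed diffusion has generator $\frac12e^{2V}\dv(e^{-2V}a\nabla)$. Adding a constant to $V$ does not change it, so we may set
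\[
\rho=e^{-2V},\qquad A=\tfrac12\rho\,a,\qquad\text{with }\av\rho=1 .
\]
Constants $c,C>0$ may depend on the law of the environment, but never on $\l$.

\subsection{Effective diffusivity}

For $p\in\R^d$ let $\phi_p$ be the corrector of $A$; see \cite{JKO}. Its gradient is stationary, centered and square integrable, and the flux $q_p=A(p+\nabla\phi_p)$ satisfies
\begin{equation}\label{divfree}
\av{q_p\cdot\nabla g}=0\qquad\text{for all }g\in H^1 .
\end{equation}
The homogenized matrix is defined by $\bar Ap=\av{q_p}$, and the effective diffusivity of the unperturbed diffusion is $\Sigma=2\bar A$. We shall use the centered vector field
\[
h_p=q_p-\rho\,\bar Ap .
\]

Let $G_s$ be convolution with the heat kernel of $\dv(\bar A\nabla)$ at time $s$. It is a self-adjoint contraction of $L^2(\Q)$, and $\|\nabla G_sg\|\le Cs^{-1/2}\|g\|$. The corrector itself need not be stationary, but for $R\ge2$ the field
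\begin{equation}\label{phiR}
\phi_p^R=\phi_p-G_{R^2}\phi_p=-\int_0^{R^2}\dv(\bar A\,G_s\nabla\phi_p)\,ds
\end{equation}
is stationary. It belongs to $H^1$, with $\|\phi_p^R\|\le CR|p|$ and $\nabla\phi_p^R=\nabla\phi_p-G_{R^2}\nabla\phi_p$. Similarly, for $g\in H^1$ and $h\in L^2(\Q)$,
\begin{equation}\label{split}
\av{gh}=\av{g\,G_{R^2}h}+\int_0^{R^2}\av{\nabla g\cdot\bar A\nabla G_sh}\,ds .
\end{equation}

\subsection{Perturbed diffusions}

Fix a unit vector $e_1$, let $0<\l\le1$, and put $F=2\l e_1$. The perturbed diffusion $X$ has generator
\[
\mathcal L^\l=\tfrac12e^{2V}\dv(e^{-2V}a\nabla)+\l\,ae_1\cdot\nabla
=\rho^{-1}e^{-F\cdot x}\dv(e^{F\cdot x}A\nabla).
\]
For measurable coefficients it is constructed in \cite[Section 7]{GMP}. We write $P_x^{\l,\o},E_x^{\l,\o}$ for the quenched law and expectation, and $\P_0^\l,\E_0^\l$ for their averages over $\Q$. Under Assumption 3, $X(t)/t$ converges $\P_0^\l$-almost surely and in $L^1$ to a deterministic vector $\ell(\l)$; see \cite{Shen,GMP}.

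Let $S(t)=\l X(t/\l^2)$, and let $\bP_x,\bE_x$ refer to the quenched law of $S$ started at $x$. The following three facts hold uniformly in $\l$, $\o$ and $x$. First,
\begin{equation}\label{expmom}
\bE_x\Big[\exp\Big(2\sup_{s\le t}|S(s)-x|\Big)\Big]\le Ce^{Ct}.
\end{equation}
For $t\le1$ this follows from Aronson's Gaussian upper bound \cite{Ar}, after a time change with bounded rate that removes the factor $\rho^{-1}$. The Markov property extends it to all $t$. In particular $\bE_x[\sup_{s\le t}|S(s)-x|^2]\le Ct^2$ for $t\geq1$, and $|\ell(\l)|\le C\l$.

Second, let $T_r$ be the hitting time of $r$ by $e_1\cdot(S-x)$. Lemmas 4.1 and 4.2 of \cite{GMP} state that $\bP_x[T_{-r}<\infty]\le Ce^{-cr}$ and $\bP_x[T_r\ge t]\le Ce^{-ct+r}$ for $r>0$. Taking $r$ to be a small multiple of $t$ gives
\begin{equation}\label{ballistic}
\bP_x[\,e_1\cdot(S(t)-x)\le ct\,]\le Ce^{-ct}.
\end{equation}

Third, for fixed $t>0$ the function $x\mapsto\bE_x[S(t)]$ is H\"older continuous on unit balls, with uniform constants. This follows from \eqref{expmom} and the parabolic Harnack inequality \cite{SC}.

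\subsection{The Einstein relation}

Our main result is a second order expansion of the velocity.

\begin{theorem}\label{main}
Let $d\ge1$ and suppose that Assumption 3 holds. There are a vector $\Gamma$ and a constant $C$ such that, for $0<\l\le1/2$,
\begin{equation}\label{expansion}
\big|\ell(\l)-\l\,\Sigma e_1-\l^2\,\Gamma\big|\le C\l^3\log^5(1/\l).
\end{equation}
In particular,
\begin{equation}\label{rate}
\Big|\frac{\ell(\l)}\l-\Sigma e_1\Big|\le C\l .
\end{equation}
In every dimension there are smooth environments with $e_1\cdot\Gamma\ne0$, so the rate in \eqref{rate} is optimal. For $d\ge2$,
\begin{equation}\label{Gamma}
p\cdot\Gamma=-4\lim_{R\to\infty}\av{\phi_{e_1}^R\;e_1\cdot h_p},\qquad p\in\R^d,
\end{equation}
and $\Gamma=0$ whenever the law of the environment is invariant under $x\mapsto-x$.
\end{theorem}

For such symmetric laws the error in the Einstein relation is therefore $O(\l^2\log^5(1/\l))$. We do not claim that the power of the logarithm is optimal.

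Without Assumption 3 the velocity is not known to exist, so the next theorem is stated for all limit points of $X(t)/t$.

\begin{theorem}\label{mixing}
Suppose that Assumption 3' holds. For every $\eps>0$ there is $\l_0>0$ such that, for $0<\l\le\l_0$,
\[
\limsup_{t\to\infty}\Big|\frac{X(t)}{\l t}-\Sigma e_1\Big|\le\eps\qquad\P_0^\l\text{-almost surely}.
\]
The same bound holds with $\E_0^\l[X(t)]$ in place of $X(t)$.
\end{theorem}

\begin{theorem}\label{counter}
Let $d\ge2$. For each of the following properties there is a smooth environment with $V=0$ that has it and satisfies Assumptions 1 and 2.

(a) For every $\l\in(0,1]$, $X(t)/t\to\l e_1$ almost surely and in $L^1(\P_0^\l)$, but $e_1\cdot\Sigma e_1>1$.

(b) The mixing bound $\alpha(r)\le C/\log r$ holds for $r\ge2$, but for every $\l\in(0,1]$,
\[
\limsup_{t\to\infty}\Big|\frac{X(t)}{\l t}-\Sigma e_1\Big|\ge\frac1{10}\qquad\P_0^\l\text{-almost surely}.
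\]
\end{theorem}

In (a) the mobility exists and differs from the diffusivity. Theorems \ref{mixing} and \ref{counter}(b) show that the mixing rate needed for the Einstein relation is logarithmic. We leave open the exponents $1<\gamma\le4d+1$.

\section{The environment seen from the particle}\label{sec:env}

This section uses only Assumptions 1 and 2. Its purpose is an exact formula for the mean displacement $m_t(\o)=E_0^{\l,\o}[X(t)]$. Given a bounded random variable $f_0$, set
\[
f_t(\o)=E_0^{\l,\o}\big[e^{-F\cdot X(t)}f_0(X(t).\o)\big],\qquad J_t=A(Ff_t-\nabla f_t).
\]
One should think of $\rho f_t$ as the density of the environment seen from the particle, and of $J_t$ as the current.

\begin{proposition}\label{identity}
For $0\le s\le t$, $R\ge2$ and $p\in\R^d$,
\begin{align*}
\av{\rho f_0\,p\cdot(m_t-m_s)}={}&(t-s)\,\l\,\av{\rho f_0}\,p\cdot\Sigma e_1+\int_s^t\av{f_r\,F\cdot h_p}\,dr\\
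&-\av{\rho(f_t-f_s)\phi_p^R}-\int_s^t\av{J_r\cdot G_{R^2}\nabla\phi_p}\,dr .
\end{align*}
\end{proposition}

We first collect the properties of $f$.

\begin{lemma}\label{density}
(i) $|f_t|\le Ce^{C\l^2t}\sup|f_0|$.

(ii) $f$ is the unique solution in $C(\R_+;L^2(\Q))\cap L^2_{\rm loc}(\R_+;H^1)$, with initial value $f_0$, of
\begin{equation}\label{forward}
\frac d{dt}\av{\rho f_t\zeta}=\av{J_t\cdot\nabla\zeta}\qquad\text{for all }\zeta\in H^1 .
\end{equation}
Moreover $\av{\rho f_t}$ is constant, and
\begin{equation}\label{basic}
\|f_t\|^2+\int_0^t\big(\|\nabla f_s\|^2+\|J_s\|^2\big)\,ds\le Ce^{C\l^2t}\|f_0\|^2 .
\end{equation}

(iii) $\av{\rho f_0\,m_t}=\int_0^t\av{J_s}\,ds$.

(iv) Let $t=\l^{-2}$. For each $\zeta\in L^2(\Q)$ there is $\tilde\zeta\in H^1$ such that $\av{\rho f_t\zeta}=\av{\rho f_0\tilde\zeta}$ and $\|\tilde\zeta\|+\l^{-1}\|\nabla\tilde\zeta\|\le C\|\zeta\|$.
\end{lemma}

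\begin{proof}
Part (i) is \eqref{expmom}.

The function $e^{-F\cdot x}f_t(x.\o)=E_x^{\l,\o}[e^{-F\cdot X(t)}f_0(X(t).\o)]$ is a weak solution of $\partial_tu=\mathcal L^\l u$ on $\R^d$. Equivalently, $\rho\,\partial_tf=-\dv J$. The field $f$ is stationary and bounded on bounded time intervals, so Caccioppoli's inequality places it in $L^2_{\rm loc}(\R_+;H^1)$. Averaging the equation gives \eqref{forward}. The choice $\zeta=1$ shows that $\av{\rho f_t}$ is constant. Testing with the solution itself gives
\[
\frac d{dt}\av{\rho f_t^2}+c\|\nabla f_t\|^2\le C\l^2\|f_t\|^2 ,
\]
which implies \eqref{basic} and uniqueness.

For (iii), let $y_t=p\cdot m_t$. Since $p\cdot x+y_t(x.\o)=E_x^{\l,\o}[p\cdot X(t)]$, the same argument shows that
\[
\rho\,\partial_ty=\dv A(p+\nabla y)+AF\cdot(p+\nabla y),\qquad y_0=0,
\]
weakly on $\Omega$. Therefore
\[
\frac d{ds}\av{\rho f_{t-s}y_s}=\av{J_{t-s}\cdot(p+\nabla y_s)}-\av{J_{t-s}\cdot\nabla y_s}=p\cdot\av{J_{t-s}},
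\]
and we integrate over $[0,t]$.

For (iv), let $P_t$ be the semigroup on $L^2(\rho\,d\Q)$ of the form
$\mathcal E(u,w)=\av{\nabla w\cdot A\nabla u}-\av{w\,AF\cdot\nabla u}$ with domain $H^1$. By \eqref{forward}, $\av{\rho f_t\zeta}=\av{\rho f_0P_t\zeta}$. After adding $C\l^2\av{\rho uw}$, the form is closed and sectorial, with an angle independent of $\l$. The theory of analytic semigroups \cite[Chapter IX]{Kato} then gives $\|P_t\zeta\|+t\|\partial_tP_t\zeta\|\le C\|\zeta\|$ at $t=\l^{-2}$. So $\tilde\zeta=P_t\zeta$ satisfies
$c\|\nabla\tilde\zeta\|^2\le\mathcal E(\tilde\zeta,\tilde\zeta)+C\l^2\|\tilde\zeta\|^2\le C\l^2\|\zeta\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
In Lemma \ref{density}(iii), decompose
\[
p=(p+\nabla\phi_p)-\nabla\phi_p^R-G_{R^2}\nabla\phi_p .
\]
By \eqref{divfree} and the symmetry of $A$,
\[
\av{J_r\cdot(p+\nabla\phi_p)}=\av{f_r\,F\cdot q_p}=\av{f_r\,F\cdot h_p}+\av{\rho f_0}\,F\cdot\bar Ap,
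\]
and $F\cdot\bar Ap=\l\,p\cdot\Sigma e_1$. By \eqref{forward}, $\int_s^t\av{J_r\cdot\nabla\phi_p^R}\,dr=\av{\rho(f_t-f_s)\phi_p^R}$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

In this section $d\ge2$, Assumption 3 holds, and $\l$ is small. We write
\[
\Lambda=\log(1/\l),\qquad t_n=n\l^{-2},\qquad D_n=\E_0^\l[S(n+1)-S(n)] .
\]
We shall prove the expansion of Theorem \ref{main} for the increments $D_n$, as long as $n=O(\Lambda)$.

\begin{proposition}\label{finite}
Let $K\geq1$. There is $C$ such that, for all small $\l$ and all integers $1\le n\le K\Lambda$,
\[
|D_n-\Sigma e_1-\l\Gamma|\le C\l^2\Lambda^5 .
\]
\end{proposition}

\subsection{Correctors}

Let $\|Z\|_{\exp}=\inf\{b>0:\av{e^{|Z|/b}}\le2\}$, and let $B_r$ be the ball of radius $r$ about the origin. Theorem 1 of \cite{AKM} bounds the Gaussian averages of the gradient, the flux and the energy density of the corrector. It applies to measurable, symmetric, uniformly elliptic coefficients with a finite range of dependence, in dimension $d\geq2$. It gives, for $|p|=1$ and $s\ge1$,
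\begin{equation}\label{AKM}
\|G_s\nabla\phi_p\|_{\exp}+\|G_s(q_p-\bar Ap)\|_{\exp}\le Cs^{-d/4},\qquad
\Big\|\int_{B_2}|\nabla\phi_p|^2\Big\|_{\exp}\le C .
\end{equation}
Assumption 3 also gives $\|G_s(\rho-1)\|\le Cs^{-d/4}$. We only use these bounds with $s^{-1/2}$ in place of $s^{-d/4}$.

\begin{lemma}\label{corr}
Let $|p|=1$ and $R\ge2$, and let $h$ be either $e_1\cdot h_p$ or $\rho-1$.

(i) $\|\phi_p^R\|_{\exp}\le C\log R$.

(ii) $|\av{gh}|\le C\log R\,\|\nabla g\|+CR^{-1}\|g\|$ for all $g\in H^1$.

(iii) $\av{\phi_{e_1}^Rh}$ has a limit as $R\to\infty$, and differs from it by at most $C/R$.
\end{lemma}

\begin{proof}
For $s\ge2$ write $G_s=G_{s/2}G_{s/2}$. Minkowski's inequality and stationarity show that the integrand in \eqref{phiR} has $\|\cdot\|_{\exp}$ norm at most $Cs^{-1/2}\|G_{s/2}\nabla\phi_p\|_{\exp}\le C/s$. The integral over $[0,2]$ is a Gaussian average of $\phi_p(0)-\phi_p(y)$. De Giorgi's estimate bounds the oscillation of $\phi_p$ on $B_1$ by $C(1+\|\nabla\phi_p\|_{L^2(B_2)})$. Hence $\|\phi_p(0)-\phi_p(y)\|_{\exp}\le C(1+|y|)$, and (i) follows.

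We have $\|G_sh\|\le C\min(1,s^{-1/2})$, and thus $\|\nabla G_sh\|\le C\min(s^{-1/2},s^{-1})$. Inserting these bounds in \eqref{split} proves (ii).

Finally, \eqref{phiR} gives
\[
\av{\phi_{e_1}^Rh}=\int_0^{R^2}\av{G_{s/2}\nabla\phi_{e_1}\cdot\bar A\nabla G_{s/2}h}\,ds .
\]
The integrand is bounded by $C\min(s^{-1/2},s^{-3/2})$, which proves (iii).
\end{proof}

In particular the limit in \eqref{Gamma} exists.

\subsection{Proof of Proposition \ref{finite}}

Let $T=(K\Lambda+1)\l^{-2}$. From now on $f$ is the solution of \eqref{forward} with $f_0=1/\rho$, and $f^{(1)}$ is the solution with initial value $1$. By Lemma \ref{density}(i) there is $M$, depending on $K$ but not on $\l$, such that
\begin{equation}\label{crude}
|f_t|+|f_t^{(1)}|\le\l^{-M}\qquad\text{for }t\le T .
\end{equation}
Set $R=\l^{-M-4}$ and $\psi=\phi_F^R=2\l\phi_{e_1}^R$. By Lemma \ref{corr}(i) we can fix $C_*$ so that, with
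\[
\eta=C_*\l\Lambda^2,
\]
the event $\mathcal B=\{|\psi|>\eta\}$ has probability at most $2R^{-4}$. Let $\theta=\max(-\eta,\min(\psi,\eta))$ and $\pi=1-\theta$. For small $\l$ we have $\frac12\le\pi\le\frac32$. The next lemma says that $\pi$ is a good approximation of $f$. We postpone its proof.

\begin{lemma}\label{energy}
We have $\|\theta-\psi\|\le C/R$. Moreover $v_t=f_t/\pi-1$ satisfies
\[
\sup_{t_1\le t\le T}\|v_t\|^2+\int_{t_1}^T\|\nabla v_t\|^2\,dt\le C\Lambda\eta^2 .
\]
\end{lemma}

Let $|p|=1$ and $h=e_1\cdot h_p$. Since $\rho f_0=1$, Proposition \ref{identity} reads
\begin{align*}
p\cdot(D_n-\Sigma e_1)={}&2\l^2\int_{t_n}^{t_{n+1}}\av{f_sh}\,ds-\l\av{\rho(f_{t_{n+1}}-f_{t_n})\phi_p^R}\\
&-\l\int_{t_n}^{t_{n+1}}\av{J_s\cdot G_{R^2}\nabla\phi_p}\,ds .
\end{align*}
By Lemmas \ref{corr}(i) and \ref{energy}, the second term is at most $C\l\cdot\Lambda^{1/2}\eta\cdot\Lambda$ in absolute value. Applying \eqref{basic} from time $t_n$, where $\|f_{t_n}\|\le C$, gives $\int_{t_n}^{t_{n+1}}\|J_s\|\,ds\le C/\l$. So the third term is $O(1/R)$, by \eqref{AKM}.

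The first term is the average of $2\av{f_sh}$ over $[t_n,t_{n+1}]$. Since $\av h=0$,
\[
2\av{f_sh}=-2\av{\theta h}+2\av{v_sh}-2\av{\theta v_sh}.
\]
Lemmas \ref{corr}(iii) and \ref{energy} give $-2\av{\theta h}=\l\,p\cdot\Gamma+O(1/R)$. By Lemma \ref{corr}(ii) and the Cauchy--Schwarz inequality, the average of $|\av{v_sh}|$ is at most
\[
C\Lambda\,\l\Big(\int_{t_1}^T\|\nabla v_s\|^2ds\Big)^{1/2}+\frac CR\le C\l\Lambda^{3/2}\eta .
\]
Finally, $|\av{\theta v_sh}|\le\eta\|v_s\|\,\|h\|\le C\Lambda^{1/2}\eta^2$. Each of these errors is $O(\l^2\Lambda^{9/2})$, which proves the proposition. \qed

\begin{proof}[Proof of Lemma \ref{energy}]
{\sl Step 1: the truncation is negligible.} H\"older's inequality gives
\[
\|\theta-\psi\|\le\|\psi\|_{L^4}\,\Q(\mathcal B)^{1/4}\le C/R .
\]
Now apply \eqref{divfree} to $g=\psi-\theta$, whose gradient is $\mathbf 1_{\mathcal B}\nabla\psi$. Since $q_F=A(F+\nabla\psi+G_{R^2}\nabla\phi_F)$, ellipticity yields
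\[
\|\mathbf 1_{\mathcal B}\nabla\psi\|\le C\l\,\Q(\mathcal B)^{1/2}+C\|G_{R^2}\nabla\phi_F\|\le C/R .
\]
As $\nabla\theta-\nabla\phi_F=-\mathbf 1_{\mathcal B}\nabla\psi-G_{R^2}\nabla\phi_F$, we obtain
\begin{equation}\label{gradtheta}
\|\nabla\theta-\nabla\phi_F\|\le C/R .
\end{equation}

{\sl Step 2: an energy inequality.} Let $u=f/\pi=1+v$. It is bounded by $2\l^{-M}$ and belongs to $L^2([0,T];H^1)$. Substituting $f=\pi u$ in the current gives
\[
J=u\,q_F-u\,\theta AF+u\,A(\nabla\theta-\nabla\phi_F)-\pi A\nabla v .
\]
Since $\rho\,\partial_tf=\rho\pi\,\partial_tv$, testing \eqref{forward} with $v$ gives $\frac12\frac d{dt}\av{\rho\pi v^2}=\av{J\cdot\nabla v}$. The first term of $J$ is the only one of order $\l$ besides the dissipation, and it does not contribute:
\[
\av{u\,q_F\cdot\nabla v}=\tfrac12\av{q_F\cdot\nabla(u^2)}=0
\]
by \eqref{divfree}. Young's inequality, \eqref{crude} and \eqref{gradtheta} therefore give
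\[
\frac d{dt}\av{\rho\pi v^2}+c\|\nabla v\|^2\le C\l^2\eta^2\|u\|^2+C\l^{-2M}R^{-2}\le C\l^2\eta^2\big(1+\av{\rho\pi v^2}\big).
\]
Note that $\l^2\eta^2T\to0$ as $\l\to0$. By Gronwall's lemma, if $\|v_s\|\le C\eta$ at some time $s$, then
\begin{equation}\label{gronwall}
\|v_t\|^2+\int_s^t\|\nabla v_r\|^2\,dr\le C\eta^2\big(1+\l^2(t-s)\big)\qquad\text{for }s\le t\le T .
\end{equation}
The same argument applies to $v^{(1)}=f^{(1)}/\pi-1$.

{\sl Step 3: the initial layer.} It remains to check that $\|v_{t_1}\|\le C\eta$. Since $|v^{(1)}_0|\le2\eta$, \eqref{gronwall} gives $\|v^{(1)}_{t_1}\|\le C\eta$. The difference $f-f^{(1)}$ has initial value $1/\rho-1$. By Lemmas \ref{density}(iv) and \ref{corr}(ii), for every $\zeta\in L^2(\Q)$,
\[
\big|\av{\rho(f_{t_1}-f^{(1)}_{t_1})\zeta}\big|=\big|\av{(1-\rho)\tilde\zeta}\big|\le C\l\Lambda\|\zeta\| .
\]
Hence $\|v_{t_1}-v^{(1)}_{t_1}\|\le C\l\Lambda\le C\eta$. We conclude by applying \eqref{gronwall} with $s=t_1$.
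\end{proof}

\section{Renewal structure}\label{sec:renewal}

We keep Assumption 3. We now show that the first $O(k)$ increments $D_n$ determine the velocity up to an error that is exponentially small in $k$, uniformly in $\l$.

\begin{proposition}\label{renewal}
There are $K$ and $C$ such that, for all small $\l$, all integers $k\ge1$ and all $y\in\R^d$,
\[
\Big|\frac{\ell(\l)}\l-y\Big|\le\max_{k\le n\le Kk}|D_n-y|+C(1+|y|)2^{-k}.
\]
\end{proposition}

We use the following results of \cite{GMP}: Theorem 5.6 and Lemma 5.8 with its proof, extended to measurable coefficients in Section 7 there. For small $\l$, on an enlargement of the annealed probability space, there are random integers $0=n_0<n_1<\cdots$, namely the regeneration times multiplied by $\l^2$. They have the following properties.
\begin{itemize}
\item The blocks $\big(n_{j+1}-n_j\,;\ S(n+1)-S(n),\ n_j\le n<n_{j+1}\big)$, $j\ge0$, are independent. Here $n$ runs over integers.
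\item Each block with $j\ge1$ has the law of block $0$ conditioned on one fixed event of probability at least $1/2$.
\item The probability that $n_1\ge t$ is at most $Ce^{-ct}$, uniformly in $\l$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{renewal}]
By \eqref{expmom} the increments $S(n+1)-S(n)$ are uniformly bounded in $L^2$, so $|D_n|\le C$. For $j=0,1$ define
\[
g_j(z)=\E\big[z^{n_{j+1}-n_j}\big],\qquad
U_j(z)=\E\sum_{n_j\le n<n_{j+1}}z^{n-n_j}\big(S(n+1)-S(n)\big).
\]
By the Cauchy--Schwarz inequality and the tail bound, the $n$th coefficient of $U_0$ is at most $Ce^{-cn}$. The second property transfers this bound to $U_1$. Hence all four functions are analytic and bounded by $C$ on a disc $|z|\le1+c$. The independence of the blocks gives, for $|z|<1$,
\[
D(z):=\sum_{n\ge0}D_nz^n=U_0(z)+\frac{g_0(z)\,U_1(z)}{1-g_1(z)} .
\]
We have $g_1(1)=1$ and $g_1'(1)\ge1$, and $|g_1''|\le C$ near $1$. So there is $\delta\in(0,1)$, independent of $\l$, such that $|1-g_1(z)|\ge\frac12|1-z|$ for $|z-1|\le4\delta$. Thus $(1-z)D(z)$ extends analytically to this disc and is bounded there by $C$. Its value at $1$ is $\ell(\l)/\l$, because the Ces\`aro means of $D_n$ converge to that vector. By the maximum principle,
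\[
D(z)=\frac{\ell(\l)/\l}{1-z}+H(z),
\]
where $H$ is analytic and $|H|\le C$ for $|z-1|\le4\delta$.

Differentiate $k$ times at $z=1-\delta$ and multiply by $\delta^{k+1}/k!$. Cauchy's estimate for $H$ on the circle of radius $2\delta$ gives
\[
\Big|\sum_{n\ge k}w_nD_n-\frac{\ell(\l)}\l\Big|\le C2^{-k},\qquad w_n=\binom nk\delta^{k+1}(1-\delta)^{n-k}.
\]
In independent trials with success probability $\delta$, the number $w_n$ is the probability that success number $k+1$ occurs at trial $n+1$. Hence $\sum_nw_n=1$. By the exponential Chebyshev inequality,
\[
\sum_{n>Kk}w_n\le2^k(1-\delta/2)^{Kk}\le2^{-k}
\]
for a large enough integer $K$. Since $|D_n|\le C$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Since $|\ell(\l)|\le C\l$, it suffices to prove \eqref{expansion} for small $\l$.

\medskip\noindent
{\it The case $d\ge2$.} Apply Proposition \ref{renewal} with $k=\lceil3\Lambda\rceil$, so that $2^{-k}\le\l^2$, and with $y=\Sigma e_1+\l\Gamma$. Proposition \ref{finite}, with $4K$ in place of $K$, then gives \eqref{expansion}.

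Reflecting the environment through the origin changes the sign of $\phi_{e_1}^R(0)$ and leaves $h_p(0)$ unchanged. So $\Gamma=0$ when the law is invariant under this reflection.

\medskip\noindent
{\it The case $d=1$.} This is an explicit computation, as in \cite{LD,FS}. Take $e_1=1$. The bounded random variable $f=\int_0^\infty e^{-Fs}A(s.\o)^{-1}ds$ satisfies $A(Ff-f')=1$. It is therefore a stationary solution of \eqref{forward}, and Lemma \ref{density}(iii) gives $\av{\rho f\,m_t}=t$. Letting $t\to\infty$ shows that $\ell(\l)=1/\av{\rho f}$.

Let $\chi(s)$ be the covariance of $\rho(\o)$ and $A(s.\o)^{-1}$. It vanishes for $s>R_0$. Since $\Sigma=2/\av{A^{-1}}$,
\[
\ell(\l)=\l\Sigma\Big(1+\l\Sigma\int_0^{R_0}e^{-2\l s}\chi(s)\,ds\Big)^{-1}.
\]
This proves \eqref{expansion}, with $\Gamma=-\Sigma^2\int_0^{\infty}\chi(s)\,ds$.

\medskip\noindent
{\it Optimality.} Let $A$ be a smooth uniformly elliptic field with a finite range of dependence, such that $\dv(Ae_1)$ is bounded and not identically zero. For example, take $(1+g)I$, where $g$ is a mollification of the indicator of a Poisson union of unit balls. For small $\delta$ set $\rho=1+\delta\dv(Ae_1)$. Then $V=-\frac12\log\rho$ and $a=2A/\rho$ define an admissible environment. Let $\Gamma_\delta$ be its second order coefficient.

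If $d\ge2$, the correctors do not depend on $\delta$. By \eqref{Gamma} and the corrector equation,
\begin{align*}
e_1\cdot(\Gamma_\delta-\Gamma_0)&=4\delta\,(e_1\cdot\bar Ae_1)\lim_{R\to\infty}\av{\phi_{e_1}^R\dv(Ae_1)}\\
&=-4\delta\,(e_1\cdot\bar Ae_1)\av{\nabla\phi_{e_1}\cdot Ae_1}
=4\delta\,(e_1\cdot\bar Ae_1)\av{\nabla\phi_{e_1}\cdot A\nabla\phi_{e_1}} .
\end{align*}
The last mean is positive, since $\nabla\phi_{e_1}=0$ would force $\dv(Ae_1)=0$. So $e_1\cdot\Gamma_\delta$ vanishes for at most one value of $\delta$.

If $d=1$, then $\chi(s)=-\delta\frac d{ds}\av{A(\o)/A(s.\o)}$. Hence $\Gamma_\delta=\delta\,\Sigma^2(\av A\av{A^{-1}}-1)$, which is nonzero for $\delta\ne0$. \qed

\section{Extension to mixing environments}\label{sec:mixing}

Here we prove Theorem \ref{mixing}. We work with the rescaled process $S$, and set
\[
w=\Sigma e_1,\qquad \Delta_t(x)=\bE_x[S(t)-x]-tw .
\]
By \eqref{expmom}, $|\Delta_t|\le Ct$ for $t\ge1$. The first step is a quenched version of the Lebowitz--Rost theorem \cite{LR}, which needs only ergodicity.

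\begin{lemma}\label{seed}
Fix $t>0$ and a bounded set $U$. Then $\sup_U|\Delta_t|\to0$ in $\Q$-probability as $\l\to0$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{identity} on $[0,t\l^{-2}]$ with $|p|=1$, and multiply by $\l$. By \eqref{split},
\[
|\av{f_r\,e_1\cdot h_p}|\le CR\|\nabla f_r\|+\|G_{R^2}h_p\|\,\|f_r\| .
\]
Using \eqref{basic} and $\|\phi_p^R\|\le CR$, we find, with $C$ depending on $t$,
\[
|\av{\rho f_0\,p\cdot\Delta_t(0)}|\le C\big(\l R+\|G_{R^2}h_p\|+\|G_{R^2}\nabla\phi_p\|\big)\|f_0\|
\]
for every bounded $f_0$. Take $f_0=p\cdot\Delta_t(0)$, let $\l\to0$, and then let $R\to\infty$. The mean ergodic theorem gives $\|\Delta_t(0)\|\to0$. Stationarity and the uniform H\"older continuity of $\Delta_t$ finish the proof.
\end{proof}

\subsection{Good and bad cells}

Fix $\eps>0$. By \eqref{expmom} there is $C_1>2\sqrt d$ such that
\begin{equation}\label{confine}
\bP_x\Big[\sup_{s\le t}|S(s)-x|\ge(C_1-2\sqrt d)\,t\Big]\le Ce^{-t}.
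\end{equation}
Choose $1<\beta<\gamma/(4d+1)$. For large integers $L_0$ and $k_0$, to be fixed below, set
\[
N_k=\lceil(k+k_0)^\beta\rceil,\qquad L_{k+1}=N_kL_k .
\]
A $k$-cell is a cube $z+[0,L_k)^d$ with corner $z\in L_k\Z^d$.

Let $\sigma_z$ be the exit time of $S$ from $z+B_{C_1L_0}$. The $0$-cell with corner $z$ is {\it good} if
\[
\big|\bE_x[S(L_0\wedge\sigma_z)-x]-L_0w\big|\le\eps L_0\qquad\text{for all }x\text{ in the cell},
\]
and {\it bad} otherwise. By \eqref{confine} and the Cauchy--Schwarz inequality, the stopping changes this expectation by at most $CL_0e^{-L_0/2}$. We fix $L_0$ so that this is at most $\eps L_0/2$.

The $(k+1)$-cell with corner $z$ is {\it bad} if $z+B_{C_1L_{k+1}}$ contains the corners of two bad $k$-cells at distance at least $6C_1L_k$ from each other. Otherwise it is {\it good}. By induction, the state of the $k$-cell with corner $z$ depends only on the environment in $\l^{-1}(z+B_{2C_1L_k})$.

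\begin{lemma}\label{cells}
If $k_0$ is large enough, and then $\l$ is small enough, the following hold for all $k\ge0$.

(i) The probability $b_k$ that a given $k$-cell is bad is at most $N_k^{-2d-1}$.

(ii) $|\Delta_{L_k}|\le3\eps L_k$ on every good $k$-cell.
\end{lemma}

\begin{proof}
For fixed $k_0$, Lemma \ref{seed} gives (i) for $k=0$ and small $\l$. If $\l\le e^{-k_0}$, then $\log(2C_1L_k/\l)\ge k+k_0$. A union bound over pairs of $k$-cells and Assumption 3' give
\[
b_{k+1}\le CN_k^{2d}\big(b_k^2+(k+k_0)^{-\gamma}\big).
\]
Suppose that $b_k\le N_k^{-2d-1}$. Since $\gamma>\beta(4d+1)$, the right side is at most $N_{k+1}^{-2d-1}$, provided $k_0$ is large. This proves (i).

Let $\eps_k$ be the supremum of $|\Delta_{L_k}|/L_k$ over good $k$-cells, so that $\eps_0\le2\eps$. Let $x$ lie in a good $(k+1)$-cell with corner $z$. The Markov property gives
\[
\Delta_{L_{k+1}}(x)=\sum_{0\le j<N_k}\bE_x\big[\Delta_{L_k}(S(jL_k))\big].
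\]
We claim that the expected number of $j<N_k$ for which $S(jL_k)$ lies in a bad $k$-cell is at most $C$.

By \eqref{confine}, the cells with corner outside $z+B_{C_1L_{k+1}}$ contribute at most $CN_ke^{-L_{k+1}}\le C$. The remaining bad cells form a set of diameter at most $CL_k$, because the $(k+1)$-cell is good. Apply the Markov property at the first $j$ for which $S(jL_k)$ is in that set. By \eqref{ballistic}, the expected number of such $j$ is at most
\[
\sup_y\sum_{j\ge0}\bP_y\big[e_1\cdot(S(jL_k)-y)\le CL_k\big]\le C .
\]
This proves the claim. Since $|\Delta_{L_k}|\le CL_k$ everywhere, we get $\eps_{k+1}\le\eps_k+C/N_k$. For large $k_0$ we have $C\sum_k1/N_k\le\eps$, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{mixing}}

For each $k$ consider the quenched martingale
\[
M_m=S(mL_k)-mL_kw-\sum_{j<m}\Delta_{L_k}(S(jL_k)),\qquad m\ge0 .
\]
Its increments have second moments at most $CL_k^2$. Each of the following events has $\P_0^\l$-probability at most $C/N_k$, where $C$ may now depend on $\eps$.
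\begin{itemize}
\item A bad $k$-cell meets $B_{C_1L_{k+2}}$. By Lemma \ref{cells}(i) this has probability at most $C(N_kN_{k+1})^db_k\le C/N_k$.
\item $S$ leaves $B_{C_1L_{k+2}}$ before time $L_{k+2}$. Here we use \eqref{confine}.
\item $|M_m|>\eps mL_k$ for some $m\ge N_k$. Here we apply Doob's $L^2$ inequality on dyadic ranges of $m$.
\item $\sup_{s\le L_k}|S(mL_k+s)-S(mL_k)|>\eps mL_k$ for some $m\ge N_k$. Here we sum Chebyshev's inequality over $m$.
\end{itemize}
Since $\sum_k1/N_k<\infty$, almost surely none of these events occurs for large $k$. For such $k$ and for $t\in[L_{k+1},L_{k+2}]$, take $m=\lfloor t/L_k\rfloor\ge N_k$. Lemma \ref{cells}(ii) then gives
\[
|S(t)-tw|\le5\eps t+|w|L_k .
\]
Thus $\limsup_{t\to\infty}|S(t)/t-w|\le5\eps$ almost surely. As $\eps$ was arbitrary, this is the first assertion. The second follows because $S(t)/t$, $t\geq1$, is bounded in $L^2$. \qed

\section{Counterexamples}\label{sec:counter}

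In this last section we prove Theorem \ref{counter}. Let $e_1,\dots,e_d$ be an orthonormal basis. Given a stationary random set $\mathcal O\subset\R^d$ and a smooth probability density $\varphi$ supported in $B_1$, put
\[
b=1-2\,\varphi*\mathbf 1_{\mathcal O},\qquad
a=I+b\,(e_1\otimes e_2+e_2\otimes e_1)+b^2\,e_1\otimes e_1,\qquad V=0 .
\]
The matrix $a$ is smooth. It is uniformly elliptic, because $|b|\le1$ and $\det a=1$. The second coordinate of the diffusion satisfies
\[
dX_2=\big(\tfrac12\partial_1b+\l b\big)(X)\,dt+dW
\]
for a standard Brownian motion $W$. Away from $\mathcal O$ the drift of $X_2$ is $\l$. On the set $\{b=-1\}$, where $\nabla b=0$, it is $-\l$. So thick parts of $\mathcal O$ are hard to cross upwards.

\begin{lemma}\label{barrier}
Let $0<\l\le1$. Almost surely, for all large $k$, there are no times $s<s'\le4^k$ such that $b(X)=-1$ on $[s,s']$ and $X_2(s')-X_2(s)\ge k^2$.
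\end{lemma}

\begin{proof}
Let $Z(t)=W(t)-\l t$. Such times would satisfy $Z(s')-Z(s)\ge k^2$. With $j=\lfloor s\rfloor$, one of the variables $\sup_{t\ge j}(Z(t)-Z(j))$ and $\sup_{j\le t\le j+1}(Z(j)-Z(t))$ is then at least $k^2/2$. The first is exponential with parameter $2\l$, and the second has a Gaussian tail. The total probability is thus at most $C4^ke^{-\l k^2}$, which is summable in $k$.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{counter}(a).}
For $k\ge k_0$ let $\Pi_k$ be independent Poisson processes on $\R$ with intensities $k2^{-k}$. Let $\mathcal O$ be the union of the layers $\{|x_2-y|\le k^2\}$ over $y\in\Pi_k$ and $k\ge k_0$. This environment is stationary and ergodic, and $b$ depends only on $x_2$. We take $k_0$ so large that $\av b>0$, and we set $H(y)=\int_0^yb$.

The one-dimensional diffusion $X_2$ has scale function $\int_0^xe^{-2\l H(y)}dy$, and $H(y)/y\to\av b>0$ as $|y|\to\infty$. Hence $X_2(t)\to+\infty$. On the other hand, $\Pi_k$ misses $[2^k,2^{k+1}]$ with probability $e^{-k}$, so almost surely it meets this interval for all large $k$. By Lemma \ref{barrier}, $X_2(t)\le2^{k+2}$ for $t\le4^k$ and large $k$. Therefore $X_2(t)/t\to0$.

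The function $x_1-H(x_2)$ has gradient $e_1-be_2$, and $a(e_1-be_2)=e_1$. It\^o's formula gives
\[
X_1(t)=H(X_2(t))+\l t+W'(t),
\]
where $W'$ is a standard Brownian motion independent of $W$. The remaining coordinates are independent Brownian motions. Since $|H(y)|\le|y|$, we get $X(t)/t\to\l e_1$ almost surely. By \eqref{expmom} the convergence also holds in $L^1$.

For $\l=0$ the same formula reads $X_1=H(W)+W'$. Hence $e_1\cdot\Sigma e_1=1+\av b^2>1$. \qed

\medskip\noindent
{\it Proof of Theorem \ref{counter}(b).}
Now let $\Pi_k$, $k\ge k_0$, be independent Poisson processes on $\R^d$ with intensities $2^{-kd}/k$. Let $\mathcal O$ be the union of the plates
\[
y+\{x:\ |x_2|\le k^2,\ |x_i|\le2^k\text{ for }i\ne2\},\qquad y\in\Pi_k,\ k\ge k_0 .
\]
This environment is stationary and ergodic. The probability that $b\ne1$ at the origin is at most $C\sum_{k\ge k_0}k2^{-k}$. Where $b=1$ we have $ae_1=\xi$, with $\xi=2e_1+e_2$. The classical bounds $\av{a^{-1}}^{-1}\le\Sigma\le\av a$ (see \cite{JKO}) thus allow us to fix $k_0$ so that $|\Sigma e_1-\xi|\le1/10$.

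Let $U,U'$ be balls of radius $r$ at distance at least $r$. After deleting the plates that come within distance $1$ of both balls, the environments in $U$ and $U'$ are independent. Such a plate must have $C2^k\ge r$. Hence $\alpha(r)$ is bounded by a multiple of the expected number of deleted plates, which gives
\[
\alpha(r)\le C\sum_{k\ge k_0:\ C2^k\ge r}\frac{2^{-kd}}k\,2^{k(d-1)}(r+k^2)\le\frac C{\log r}.
\]

The events that $\Pi_k$ has a point $y$ with $|y-2^{k-3}\xi|\le2^{k-5}$ are independent, and their probabilities are at least $c/k$. So almost surely infinitely many of them occur. Such a point satisfies
\[
|y|\le0.32\cdot2^k,\qquad \tfrac3{32}2^k\le y_2\le\tfrac5{32}2^k .
\]
Consider a path with $\limsup_{t\to\infty}|X(t)/(\l t)-\Sigma e_1|<1/10$. Then $|X(t)-\l t\xi|\le\l t/5$ for all large $t$. Let $k$ be a large index for which the event above occurs, and let $s_k=2^{k-2}/\l\le4^k$. Then
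\[
X_2(0)<y_2-k^2,\qquad X_2(s_k)\ge\tfrac15\,2^k>y_2+k^2,\qquad\sup_{t\le s_k}|X(t)|\le0.62\cdot2^k .
\]
So before time $s_k$ the path crosses the slab $\{|x_2-y_2|\le k^2-1\}$ upwards, while staying within distance $2^k-1$ of $y$. During the crossing $b(X)=-1$. This happens for infinitely many $k$, so by Lemma \ref{barrier} such paths have probability zero. \qed

\end{document}
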